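\documentclass[a4paper,reqno,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\jb}[1]{\langle #1\rangle}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\C{\mathbb C}
\def\E{\mathcal E}\def\ep{\varepsilon}\def\one{\mathbf 1}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\def\supp{\operatorname{supp}}

\title{Strichartz estimates for Schr\"odinger equations with slowly decaying potentials of either sign}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove global-in-time Strichartz estimates on the continuous subspace of $-\Delta+V$ in dimensions $n\ge2$ for potentials of size $|x|^{-\mu}$, $0<\mu<2$. Near infinity, $V$ is either repulsive, or attractive and radial, up to a short-range term. Local singularities are allowed and no spectral condition is imposed. In particular, all admissible homogeneous estimates hold for the hydrogen atom. The two signs differ only at the double endpoint inhomogeneous estimate, which always holds in the repulsive case and never in the attractive case. We also show that radial symmetry cannot be removed in the attractive case, and that our short-range exponent is optimal.
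\end{abstract}

\section{Introduction}
\subsection{Main results}
Let $n\ge2$, let $H=-\Delta+V$ on $\R^n$, and put $P=\one_{(0,\infty)}(H)$. We study the Strichartz estimates
\begin{align}
\label{hom}\norm{e^{-itH}Pu_0}_{L^p(\R;L^q)}&\le C\norm{u_0}_{L^2},\\
\label{inh}\Big\|\int_0^te^{-i(t-t')H}PF(t')dt'\Big\|_{L^p(\R;L^q)}&\le C\norm{F}_{L^{\tilde p'}(\R;L^{\tilde q'})},
\end{align}
where $(p,q)$ and $(\tilde p,\tilde q)$ are admissible, that is,
\[p\ge2,\qquad 2/p=n(1/2-1/q),\qquad (n,p,q)\ne(2,2,\infty).\]
We fix $\mu\in(0,2)$ and assume that $V=V_0+W$, where $V_0,W$ are real and
\begin{itemize}
\item[(V1)] $V_0\in C^\infty(\R^n)$ and $|\partial^\alpha V_0(x)|\le C_\alpha\jb x^{-\mu-|\alpha|}$ for all $\alpha$;
\item[(V2)] $W\in L^d_{\rm loc}$ for some $d>n/2$, and $W(x)=O(|x|^{-1-\mu/2-\delta})$ at infinity for some $\delta>0$.
\end{itemize}
We consider a repulsive and an attractive condition, required only for large $|x|$ and with some $c>0$:
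\begin{itemize}
\item[(R)] $-x\cdot\nabla V_0\ge c|x|^{-\mu}$;
\item[(A)] $V_0$ is radial and $-x\cdot\nabla V_0-2V_0\ge c|x|^{-\mu}$.
\end{itemize}
Integration along rays gives $V_0\sim|x|^{-\mu}$ at infinity under (R), and $-V_0\sim|x|^{-\mu}$ under (A). We define $H$ as a form sum. By Lemma \ref{positive} below, $P$ is the projection onto its absolutely continuous subspace.

\begin{theorem}\label{main}
Assume {\rm(V1)}, {\rm(V2)} and either {\rm(R)} or {\rm(A)}.
\begin{itemize}
\item[\rm(1)] The estimate \eqref{hom} holds for every admissible pair, and \eqref{inh} holds for all admissible pairs with $(p,\tilde p)\ne(2,2)$.
\item[\rm(2)] If $n\ge3$ and $p=\tilde p=2$, then \eqref{inh} holds under {\rm(R)} and fails under {\rm(A)}.
\end{itemize}
\end{theorem}

Since $|x-a|^{-\mu}-|x|^{-\mu}=O(|x|^{-1-\mu})$, we obtain the following. The hydrogen atom is the case $n=3$, $\mu=N=1$, $Z<0$.

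\begin{corollary}
Let $V=\sum_{i=1}^NZ_i|x-a_i|^{-\mu}$ with real $Z_i$ and $Z=\sum Z_i\ne0$. Then {\rm(1)} holds. For $n\ge3$, the double endpoint estimate holds if and only if $Z>0$.
\end{corollary}

The low energy resolvent estimates of Fournais--Skibsted \cite{FS} for attractive potentials require no symmetry. One might therefore expect that the word ``radial'' can be deleted from (A). This is false.

\begin{theorem}\label{counter}
Let $n\ge2$ and $0<\mu<2$. Each of the following classes contains a smooth potential for which \eqref{hom} fails for every admissible pair with $p<\infty$.
\begin{itemize}
\item[\rm(1)] Given $\ep>0$, the potentials $V=V_0$ satisfying {\rm(V1)} and
\[|\partial^\alpha(V+\jb x^{-\mu})|\le\ep\jb x^{-\mu-|\alpha|},\qquad x\in\R^n,\ |\alpha|\le1.\]
\item[\rm(2)] Given $b<1+\mu/2$ and a radial $V_0$ satisfying {\rm(V1)}, the potentials $V_0+W$ with $|W|\le C\jb x^{-b}$.
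\end{itemize}
\end{theorem}

\begin{remark}
For small $\ep$, the potentials in (1) satisfy the virial inequality $-x\cdot\nabla V-2V\ge c\jb x^{-\mu}$ on all of $\R^n$. Part (2) shows that the exponent $1+\mu/2$ in (V2) cannot be lowered, for either sign. We do not settle the borderline case $\delta=0$. Nor do we treat, under (A), non-radial symbols whose order lies in $[-1-\mu/2,-\mu)$.
\end{remark}

Let us compare these theorems with earlier work. Potentials decaying at least like $|x|^{-2}$ can be treated as perturbations of $-\Delta$; see \cite{RS,BPST}. For slower decay, Goldberg--Vega--Visciglia \cite{GVV} gave counterexamples among nonnegative homogeneous potentials vanishing on a ray. Mizutani \cite[Theorem 1.1]{Miz} proved \eqref{hom} and \eqref{inh} for all admissible pairs when $W=0$, (V1) and (R) hold, and $V\ge c\jb x^{-\mu}$ everywhere. He also treated $Z|x|^{-\mu}$, $Z>0$, plus a small symbol of order $-1-\mu$ when $n\ge3$, and Taira \cite{Tai} extended this to $n=2$. Case (R) of Theorem \ref{main} contains these results. It removes positivity and smallness, admits rough perturbations, and allows negative and zero eigenvalues. Its proof uses \cite[Theorem 1.1]{Miz}.

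Case (A) is the main contribution and is independent of \cite{Miz}. Here the eigenvalues accumulate at zero. The resolvent near zero was studied in \cite{Yaf1,FS,IT}, and Hoshiya--Taira \cite{HT} recently proved dispersive estimates for $n=1$. For the hydrogen atom, Gao--Jia--Zhang \cite{GJZ} showed that the sharp $L^1\to L^\infty$ decay rate of $e^{-itH}P$ is $|t|^{-1}$ instead of $|t|^{-3/2}$, so the usual route to \eqref{hom} is closed. To our knowledge, \eqref{hom} was not known for any attractive slowly decaying potential in dimension $n\ge2$.

\subsection{Notation}
We write $\jb x=(1+|x|^2)^{1/2}$, $L^2_m=\jb x^{-m}L^2$, $L^p_tL^q_x=L^p(\R;L^q(\R^n))$ and $\jb{f,g}=\int f\bar g$. A norm without subscript is an $L^2$ norm in all free variables, or an operator norm on $L^2$. For $n\ge3$ we put $2^*=2n/(n-2)$ and $2_*=(2^*)'$. We set
\[H_0=-\Delta+V_0,\qquad G(z)=(H-z)^{-1},\qquad \Gamma F(t)=\int_{-\infty}^te^{-i(t-t')H}F(t')dt',\]
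and define $G_0,\Gamma_0$ in the same way from $H_0$. Constants in $\lesssim$ and $\sim$ never depend on the energy, the angular momentum or the dyadic scale.

\subsection{Outline of the proof}
Under (A), a particle of energy $\lambda^2$ at radius $R$ has speed $v\sim\lambda+R^{-\mu/2}$. It spends a time $R/v$ at that scale, and its angular momentum is at most of order $\rho=Rv$. As in Staffilani--Tataru \cite{ST}, local smoothing gives the Strichartz estimate on each dyadic annulus. The problem is to sum over the annuli.

The part with angular momentum $\gtrsim\rho$ has square summable local smoothing norms. The remaining part is, up to a summable error, a superposition of WKB waves. Between two annuli of radii $R_j\ll R_l$, these waves violate the free dispersive bound by the factor $(v_j/v_l)^{(n-2)/2}$. We interpolate this weaker bound with local smoothing, rather than with conservation of mass. The loss then turns into the gain $(\rho_j/\rho_l)^{1/q}$, even at the endpoint.

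Section 2 deals with positive energies. Sections 3 and 4 prove Theorem \ref{main} under (A) and (R), respectively. Section 5 proves Theorem \ref{counter}. Its first example is built around a spiral orbit along which waves refocus completely at infinitely many scales.

\section{Preliminaries}
We may modify $V_0$ on a compact set and absorb the change in $W$. Fix $s$ with
\[\kappa:=s-\tfrac12-\tfrac\mu4>0,\qquad 2s<\min\{2,\ 1+\mu,\ 1+\mu/2+\delta\}.\]
For a large $R_0$, the functions $W$, $\nabla V_0$ and $|x|^{-2}$ are $O(|x|^{-2s})$ on $|x|\ge R_0$. We take $d<\infty$ and write
\[W=AKA,\qquad A=A_1+\jb x^{-s},\qquad A_1=|W|^{1/2}\one_{|x|<R_0}\in L^{2d},\]
with a bounded real function $K$.

We often use Caccioppoli's inequality. If $(-\Delta+U)\psi=g$ and $|U|\lesssim v^2$ in $\Omega'$, and $\operatorname{dist}(\Omega,\R^n\setminus\Omega')\gtrsim1/v$, then
\begin{equation}\label{cacc}
\norm{\nabla\psi}_{L^2(\Omega)}\lesssim v\norm\psi_{L^2(\Omega')}+v^{-1}\norm g_{L^2(\Omega')}.
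\end{equation}
We also need three known facts.
\begin{itemize}
\item[(F1)] For $m>1/2$, $\jb x^{-m}G_0(z)\jb x^{-m}$ extends norm continuously from either half-plane to $(0,\infty)$, and is $O(|z|^{-1/2})$ for $\Re z\ge1$. For $g\in L^2_m$ and $E>0$, the radiation condition $(\partial_r\mp i\sqrt E)G_0(E\pm i0)g\in L^2_{-1/2+\ep}$ holds for some $\ep>0$. See \cite{IS} and \cite[Chapter 11]{Yaf2}.
\item[(F2)] If $E,\ep>0$ and $\psi\in H^1_{\rm loc}\cap L^2_{-1/2+\ep}$ solves $H\psi=E\psi$, then $\psi=0$ \cite{KoT}.
\item[(F3)] An $H^1_{\rm loc}$ solution of $H\psi=0$ on a connected open set is zero if it vanishes on a ball \cite{ABG,JK}.
\end{itemize}

\begin{lemma}\label{positive}
The operator $AG(z)A$ extends continuously from either half-plane to $(0,\infty)$. For each $\ep>0$, it is uniformly bounded on $\{\Re z\ge\ep,\ 0<|\Im z|\le1\}$. For $g\in L^2_s$, the functions $G(E\pm i0)g$ satisfy the radiation condition, and
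\[\norm{\jb x^{-s}G(E\pm i0)\jb x^{-s}}\lesssim E^{-1/2},\qquad E\ge1.\]
\end{lemma}

\begin{proof}
Let $G_1=G_0(-C)$ with $C$ large. Then
\begin{equation}\label{iterate}
G_0(z)=G_1+(z+C)G_1^2+(z+C)^2G_1G_0(z)G_1.
\end{equation}
The operators $AG_1A$ and $AG_1\jb x^m$, $m<s$, are compact. Hence $AG_0(z)A$ is compact and continuous up to $(0,\infty)$. Since $G_1A$ maps $L^2$ into $H^1\cap L^2_s$, the radiation condition in (F1) also holds for $g\in AL^2$. We use the identity
\begin{equation}\label{BS}
G=G_0-G_0AK(1+AG_0AK)^{-1}AG_0.
\end{equation}
Suppose that $(1+AG_0(E+i0)AK)f=0$ with $E>0$, and put $\psi=-G_0(E+i0)AKf$. Then $A\psi=f$ and $H\psi=E\psi$. The form of the nonnegative operator $\Im AG_0(E+i0)A$ takes the value $-\Im\jb{f,Kf}=0$ at $Kf$, so this operator annihilates $Kf$. Thus $\psi$ satisfies both radiation conditions and lies in $L^2_{-1/2+\ep}$. By (F2), $f=0$. By the Fredholm alternative, the inverse in \eqref{BS} is continuous up to $(0,\infty)$.

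It remains to consider large $E=\Re z$ with $|\Im z|\le1$. Put $T=E^{-1/2}$, and let $(p,q)$ be admissible with $1/q=1/2-1/(2d)$. Then $p>2$. Suppose that $(H_0-z)\psi=A_1f+g$. Take $\chi\in C_0^\infty$ equal to $1$ near $\{|x|\le R_0\}$, and an open ball $B\supset\supp\chi$. Apply the free Strichartz estimates to $e^{-itE}\chi\psi$ on $[0,T]$, and bound the commutator by \eqref{cacc}. This gives
\[T^{1/p}\norm{A_1\psi}\lesssim T^{1/p}\norm{\chi\psi}_{L^q}\lesssim\norm\psi_{L^2(B)}+T\norm g_{L^2(B)}+T^{1-1/p}\norm f.\]
With $f=0$ and (F1) we get $\norm{AG_0(z)\jb x^{-s}}\lesssim T^{1-1/p}$. With $g=0$ and the adjoint of this bound we get $\norm{AG_0(z)A}\lesssim T^{1-2/p}\to0$. Since $T^{2-2/p}\le T$, the remaining assertions follow from \eqref{BS}.
\end{proof}

If $(p,\tilde p)\neq(2,2)$, then $p>\tilde p'$, and \eqref{inh} follows from \eqref{hom} by the Christ--Kiselev lemma \cite{CK}. We therefore only consider \eqref{hom} and the double endpoint.

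\section{The attractive case}
Assume (A). Choose $\theta_0\in(1,2)$ close to $2$ and enlarge $R_0$ so that, for $r\ge R_0$,
\[-V_0\sim r^{-\mu},\qquad -r^2V_0\ge1,\qquad -(r^2V_0)'\gtrsim r^{1-\mu},\qquad -(r^{\theta_0}V_0)'\ge0.\]
For $\lambda>0$ set
\[I_\lambda=[\lambda^2/2,3\lambda^2],\qquad v(r)=(\lambda^2-V_0(r))^{1/2},\qquad\rho(r)=rv(r).\]
Then $\rho\ge1$ is increasing, and
\begin{equation}\label{growth}
v\sim\lambda+r^{-\mu/2}\gtrsim\jb\lambda r^{-\mu/2},\qquad \rho(r)/\rho(r')\gtrsim(r/r')^{1-\mu/2}\quad(r\ge r').
\end{equation}
Let $\Lambda=(-\Delta_{S^{n-1}}+(n-2)^2/4)^{1/2}$. Its eigenvalues are $\nu=\ell+(n-2)/2$, $\ell=0,1,\dots$. Conjugation by $r^{(n-1)/2}$ turns $-\Delta$ into $-\partial_r^2+(\Lambda^2-1/4)/r^2$.

\subsection{Partial waves}
Let $r_\nu$ be the least $r\ge R_0$ with $\rho(r)\ge2\nu$. For $E\in I_\lambda$ put $k^2=E-V_0(r)-\nu^2/r^2$. On $r\ge r_\nu$ we have $k^2\ge v^2/4$, so $k\sim v$. There the functions
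\[e_\pm(r,E,\nu)=k^{-1/2}\exp\Big(\pm i\int_{r_\nu}^rk\,dr\Big)\]
have Wronskian of modulus $2$ and satisfy
\begin{equation}\label{wkb}
e_\pm''+k^2e_\pm=k^{1/2}(k^{-1/2})''e_\pm=O(r^{-2})e_\pm.
\end{equation}

\begin{lemma}\label{ode}
Let $w$ vanish near $R_0$ and solve $w''+k^2w=f$ on $[R_0,\infty)$, with
\[M^2:=\jb\lambda^{-1}(\norm{r^{-s}w}^2+\norm{r^sf}^2)<\infty.\]
Then there is $c=(c_+,c_-)\in\C^2$ such that
\begin{gather}
\label{ode1}v^{1/2}\Big|w-\sum_\pm c_\pm e_\pm\Big|+v^{-1/2}\Big|w'-\sum_\pm c_\pm e_\pm'\Big|\lesssim r^{-\kappa}M,\qquad r\ge r_\nu,\\
\label{ode2}\int_{R_0}^{r_\nu}v|w|^2\frac{dr}r\lesssim|c|^2+r_\nu^{-2\kappa}M^2.
\end{gather}
\end{lemma}

\begin{proof}
Write $(w,w')=\sum_\pm c_\pm(r)(e_\pm,e_\pm')$ on $r\ge r_\nu$. By \eqref{wkb}, $|c_\pm'|\lesssim v^{-1/2}(|f|+r^{-2}|w|)$. By \eqref{growth} and Cauchy--Schwarz, $\int_r^\infty|c_\pm'|\lesssim r^{-\kappa}M$. This proves \eqref{ode1} with $c_\pm=c_\pm(\infty)$.

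For \eqref{ode2} we may assume $r_\nu>R_0$, so that $\rho(r_\nu)=2\nu$. Let $r_*=\ep r_\nu$ with a small fixed $\ep$, and set
\[m(r)=v(r_\nu)^{-1}\max\{r/r_*,(r/r_*)^{\theta_0}\}\sim r/\nu,\qquad R_0\le r\le r_\nu.\]
For $r<r_*$, \eqref{growth} gives $(rk^2)'\ge(\nu^2-C\rho^2)/r^2\ge\nu^2/(2r^2)$. For $r>r_*$ we have $(r^{\theta_0}k^2)'\ge(2-\theta_0)r^{\theta_0-3}\nu^2$. Hence $m'\ge m/r$ and $(mk^2)'\gtrsim\nu/r^2\gtrsim v/r$. It follows that
\begin{align*}
\big(m|w'|^2+mk^2|w|^2\big)'&=m'|w'|^2+(mk^2)'|w|^2+2m\Re(f\bar w')\\
&\ge C^{-1}v|w|^2/r-mr|f|^2.
\end{align*}
Integrate over $[R_0,r_\nu]$. The boundary term is controlled by \eqref{ode1}. Since $s<1$, we also have $mr\sim r^2/\rho(r_\nu)\lesssim\jb\lambda^{-1}r^{2s}r_\nu^{-2\kappa}$. This gives \eqref{ode2}.
\end{proof}

We apply the lemma as follows. Let $(H-E)\psi=g$ with $E\in I_\lambda$, $\psi\in L^2_{-s}$ and $g\in L^2_s$. Let $\chi_0(r)$ vanish near $[0,R_0]$ and equal $1$ for $r\ge2R_0$. Expand $\chi_0r^{(n-1)/2}\psi=\sum_Yw_Y(r)Y$ in an orthonormal basis of spherical harmonics. We put the terms containing $W$, $1/(4r^2)$, $g$ and derivatives of $\chi_0$ into $f$. Each $w_Y$ then satisfies the hypothesis, and \eqref{cacc} gives
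\begin{equation}\label{Msum}
\sum_YM_Y^2\lesssim\jb\lambda\norm\psi^2_{L^2_{-s}}+\norm g_{L^2_s}^2.
\end{equation}
We call the resulting numbers $c_{\pm,Y}$ the \emph{amplitudes} of $\psi$.

\subsection{The threshold}
For relatively compact $W$, versions of Lemma \ref{rellich} and Proposition \ref{lap} are in \cite{FS}; see also \cite{IT}. We give proofs which cover our singularities and also yield the failure of the double endpoint estimate. The first proof adapts the monotonicity method going back to Kato \cite{Kat1}.

\begin{lemma}\label{rellich}
If $H\psi=0$ near infinity and $\int_{R<|x|<2R}|\psi|^2\lesssim R^{1+\mu/2-2\kappa}$ for large $R$, then $\psi$ vanishes near infinity.
\end{lemma}

\begin{proof}
In this proof $v=(-V_0)^{1/2}$, $w=r^{(n-1)/2}\psi$, and norms are taken in $L^2(S^{n-1})$. We have
\[w''+(v^2-\Lambda^2/r^2)w=f,\qquad\norm f\lesssim r^{-1-2\kappa}v\norm w.\]
Put $\sigma=\int_{R_0}^rv\sim rv$, $y=v^{1/2}w$ and $b=(rv)^{-2}$, and denote $d/d\sigma$ by a dot. Then $\norm{\ddot y+y-b\Lambda^2y}=o(\sigma^{-1})\norm y$, and $-\sigma\dot b\gtrsim b$ by (A). For small $\ep>0$ let
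\[F_1=\norm{\dot y}^2+\Big(1+\frac\ep{2\sigma}\Big)\norm y^2-b\norm{\Lambda y}^2.\]
For large $\sigma$,
\begin{align*}
\sigma^{1-\ep}\frac{d}{d\sigma}(\sigma^\ep F_1)={}&(\ep+o(1))(\norm{\dot y}^2+\norm y^2)+\ep\Re\jb{y,\dot y}\\
&+(-\sigma\dot b-\ep b)\norm{\Lambda y}^2\ \ge0.
\end{align*}
The hypothesis and \eqref{cacc} give $\int_R^{2R}(\norm{\dot y}^2+\norm y^2)dr/r\lesssim R^{-2\kappa}$. Thus $\liminf\sigma^\ep F_1\le0$ if $\ep<2\kappa$, and therefore $F_1\le0$ for large $r$.

Next, for $N\ge0$ put $z=r^Nw$ and
\[F_2=r^2\norm{z'}^2+(r^2v^2+N(N+1))\norm z^2-\norm{\Lambda z}^2.\]
The equation gives
\[F_2'=(2+4N)r\norm{z'}^2+(r^2v^2)'\norm z^2+2r^{2+N}\Re\jb{f,z'}.\]
This is nonnegative for $r\ge r_1$, with $r_1$ independent of $N$. Suppose that $w(r_2)\ne0$ for some $r_2\ge r_1$. For large $N$ we have $F_2(r_2)>0$, and hence $F_2>0$ on $[r_2,\infty)$. For large $r$, the inequality $r^{-2-2N}F_2-vF_1>0$ yields
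\[\Big(\frac Nr-\frac{v'}{2v}\Big)(\norm w^2)'>\Big(\frac{\ep v^2}{2\sigma}-\frac{C_N}{r^2}\Big)\norm w^2.\]
Since $v^2/\sigma\sim v/r\gg r^{-2}$, we obtain $(\norm w^2)'>cv\norm w^2$ for large $r$, with some $c>0$. So $\norm w^2\gtrsim e^{c\sigma}$, contrary to the hypothesis.
\end{proof}

\begin{lemma}\label{compact}
Let $E_m\downarrow0$, and let $g_m\to g$ in $L^2_s$, where $g$ has compact support. Suppose that $\psi_m=G(E_m+i0)g_m$ is bounded in $L^2_{-s}$ and that $\Im\jb{\psi_m,g_m}\to0$. Then a subsequence of $\psi_m$ converges in $L^2_{-s}$ to a compactly supported $\psi\in H^1$ with $H\psi=g$.
\end{lemma}

\begin{proof}
Consider the amplitudes of $\psi_m$, with $\lambda^2=E_m$. The radiation condition and \eqref{ode1} force $c_{-,Y}=0$, so $\Im(\bar w_Yw_Y')\to|c_{+,Y}|^2$ as $r\to\infty$. Use Green's formula on $|x|<2R_0$. Then integrate $(\Im\bar w_Yw_Y')'=\Im\bar w_Yf_Y$ over $r>2R_0$ and sum over $Y$. The sum converges absolutely by \eqref{Msum}, and we obtain
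\[\sum_Y|c_{+,Y}|^2=\Im\jb{\psi_m,g_m}.\]
By Lemma \ref{ode}, with \eqref{ode2} used for the modes having $r_\nu>R$,
\[R^{-1-\mu/2}\int_{R<|x|<2R}|\psi_m|^2\lesssim\Im\jb{\psi_m,g_m}+R^{-2\kappa},\qquad R\ge2R_0.\]
Hence the tails of $\psi_m$ are uniformly small in $L^2_{-s}$. The equation bounds $\psi_m$ in $H^1_{\rm loc}$, so a subsequence converges in $L^2_{-s}$. The limit solves $H\psi=g$ and satisfies the hypothesis of Lemma \ref{rellich}.
\end{proof}

\begin{proposition}\label{lap}
For all $E>0$, $\norm{\jb x^{-s}G(E\pm i0)\jb x^{-s}}\lesssim\jb E^{-1/2}$.
\end{proposition}

\begin{proof}
Otherwise, by Lemma \ref{positive}, there are $E_m\downarrow0$ and $g_m\to0$ in $L^2_s$ with $\norm{\psi_m}_{L^2_{-s}}=1$. Lemma \ref{compact} gives a nonzero compactly supported solution of $H\psi=0$, contradicting (F3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (2) under {\rm(A)}]
Take a small ball on which $V$ is bounded and $H\phi=0$ has a positive solution $\phi$. Let $0\le g\in C_0^\infty$ be nonzero and supported in a smaller concentric ball $B$.

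Suppose that the double endpoint estimate holds. Then convolution with $\one_{t>0}\jb{e^{-itH}Pg,g}$ is bounded on $L^2(\R)$. Its Fourier--Laplace transform $-i\jb{G(z)Pg,g}$ is therefore bounded for $\Im z>0$. Letting $z\to-\ep$ and then $\ep\downarrow0$, we find
\[\int_0^\infty E^{-1}\Im\jb{G(E+i0)g,g}\,dE<\infty.\]
Thus $\Im\jb{G(E_m+i0)g,g}\to0$ for some $E_m\downarrow0$. Proposition \ref{lap} and Lemma \ref{compact} give a compactly supported $\psi$ with $H\psi=g$. By (F3), $\supp\psi\subset\overline B$. Hence $0<\jb{g,\phi}=\jb{\psi,H\phi}=0$, a contradiction.
\end{proof}

\subsection{Estimates on one annulus}
For $j\ge2$ put $R_j=2^jR_0$, $v_j=v(R_j)$, $\rho_j=R_jv_j$, $t_j=R_j/v_j$ and
\[\Omega_j=\{R_j\le|x|<2R_j\},\qquad\Omega_j^*=\{R_j/2<|x|<4R_j\}.\]
We write $\norm\cdot_{(j)}$ for the norm of $L^2(\R\times\Omega_j^*)$.

\begin{lemma}\label{local}
Let $z=\int_{I_\lambda}e^{-itE}\hat z(E)dE$ solve $(i\partial_t-H_0)z=g$ in $\R\times\Omega_j^*$. For every admissible pair,
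\[\norm z_{L^p(\R;L^q(\Omega_j))}\lesssim t_j^{-1/2}\norm z_{(j)}+t_j^{1/2}\norm g_{(j)}.\]
\end{lemma}

\begin{proof}
Take cutoffs $\chi,\tilde\chi\in C_0^\infty(\Omega_j^*)$ at scale $R_j$, with $\chi=1$ on $\Omega_j$ and $\tilde\chi=1$ on $\supp\chi$. By \eqref{cacc} and Plancherel's theorem,
\[\norm{(i\partial_t+\Delta-\tilde\chi V_0)(\chi z)}\lesssim\norm g_{(j)}+t_j^{-1}\norm z_{(j)}.\]
The derivatives of order $|\alpha|\ge2$ of the rescaled potential $t_j(\tilde\chi V_0)(t_j^{1/2}x)$ are $O(R_j^{-\mu}v_j^{-2}\rho_j^{1-|\alpha|/2})=O(1)$. For such potentials, Fujiwara \cite{Fuj} proved the $L^1\to L^\infty$ bound $C|t|^{-n/2}$ for $0<|t|\le c$, with $c,C$ depending only on these derivative bounds. By \cite{KT}, $-\Delta+\tilde\chi V_0$ satisfies uniform Strichartz estimates on intervals of length $t_j$.

Partition $\R$ into such intervals. On each, take as initial time one at which $\norm{\chi z(t)}^2$ does not exceed its mean, and bound the $L^1_tL^2_x$ norm of the source by Cauchy--Schwarz. Summing the squares gives the claim, since $p\ge2$.
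\end{proof}

\subsection{Almost orthogonality of the annuli}
Fix real cutoffs $\varphi\in C_0^\infty((1/2,3))$ and $\beta\in C_0^\infty((-2,2))$, equal to $1$ on $[1,2]$ and $[-1,1]$, respectively. Put $\beta_j(\nu)=\beta(\nu/(\ep_0\rho_j))$ with a small fixed $\ep_0$. In particular, $r_\nu\le R_j/2$ on $\supp\beta_j$. For $c\in L^2(I_\lambda\times S^{n-1})$ define, on $\R\times\Omega_j^*$,
\[S_j^\pm c=r^{-(n-1)/2}\int e^{-itE}\varphi(E/\lambda^2)\beta_j(\Lambda)e_\pm(r,E,\Lambda)c(E)\,dE.\]
By Plancherel's theorem and \eqref{wkb},
\begin{equation}\label{Sj}
t_j^{-1/2}\norm{S_j^\pm c}_{(j)}\lesssim\norm c,\qquad t_j^{1/2}\norm{(i\partial_t-H_0)S_j^\pm c}_{(j)}\lesssim\rho_j^{-1}\norm c.
\end{equation}

\begin{proposition}\label{orth}
If $(p,q)$ is admissible and $p\le q$, then
\[\sum_j\norm{S_j^\pm c}^2_{L^p(\R;L^q(\Omega_j))}\lesssim\norm c^2.\]
\end{proposition}

Put $T_j=\one_{\Omega_j}S_j^\pm$. By \eqref{growth}, there is $j_0\ge3$ such that $\beta_l\beta_j=\beta_j$ whenever $l\ge j+j_0$. The operator $T_lT_j^*$ has a kernel of the form $\mathcal K(t-t',x,x')$.

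\begin{lemma}\label{kernel}
For $l\ge j+j_0$ and $1\le b\le\infty$,
\[\big\|\sup_{x,x'}|\mathcal K(\cdot,x,x')|\big\|_{L^b(\R)}\lesssim t_l^{1/b-n/2}(v_j/v_l)^{(n-2)/2}.\]
\end{lemma}

\begin{proof}
Changing the sign $\pm$ conjugates $\mathcal K$ and reverses $t$, so we treat the sign $+$. Let $r=|x|\sim R_l$ and $r'=|x'|\sim R_j$, and let $\theta$ be the angle between $x$ and $x'$. Denote by $Z_\nu(\theta)$ the kernel of the eigenprojection of $\Lambda$ at $\nu$. Then $\mathcal K=(rr')^{-(n-1)/2}(v_jv_l)^{-1/2}\Sigma$, where
\begin{gather*}
\Sigma=\sum_\nu Z_\nu(\theta)\int e^{i(\Phi-tE)}a\,dE,\qquad\Phi(E,\nu)=\int_{r'}^rk\,dr,\\
a=\varphi(E/\lambda^2)^2\beta_j(\nu)\Big(\frac{v_jv_l}{k(r')k(r)}\Big)^{1/2}.
\end{gather*}

\emph{Step 1: the zonal kernels.} We have $|Z_\nu|\lesssim\jb\nu^{n-2}$. For $\nu\ge1$,
\begin{equation}\label{zonal}
Z_\nu(\theta)=\sum_\pm e^{\pm i\nu\theta}b_\pm(\nu,\theta),\qquad|\partial_\nu^mb_\pm|\lesssim\nu^{n-2-m}(1+\nu\sin\theta)^{-(n-2)/2},
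\end{equation}
where $b_\pm$ is smooth in the real variable $\nu$. This is clear for $n=2$. For $n\ge3$ and $\theta\le\pi/2$, Mehler's formula for Gegenbauer polynomials reads
\[Z_\nu(\theta)=C_nZ_\nu(0)(\sin\theta)^{3-n}\theta\int_{-1}^1e^{i\nu\theta y}(\cos\theta y-\cos\theta)^{(n-4)/2}dy.\]
Here $Z_\nu(0)$ is a polynomial of degree $n-2$ in $\nu$. The other non-oscillatory factors combine into $(1-y^2)^{(n-4)/2}$ times a smooth function of $(\theta,y)$. Each endpoint $y=\pm1$ thus contributes $e^{\pm i\nu\theta}$ times a symbol of order $-(n-2)/2$ in $\nu\theta$, which gives \eqref{zonal}. For $\theta>\pi/2$ use $Z_\nu(\theta)=(-1)^\ell Z_\nu(\pi-\theta)$.

\emph{Step 2: the phase.} We work on the rectangle $E\in I_\lambda$, $0\le\nu\le2\ep_0\rho_j$. By \eqref{growth}, and since $\ep_0$ is small,
\begin{equation}\label{first}
|\partial_E\Phi|\lesssim t_l,\qquad-\partial_\nu\Phi=\int_{r'}^r\frac{\nu\,dr}{r^2k}\sim\frac\nu{\rho_j},\qquad|\partial_\nu\Phi|\le1.
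\end{equation}
The function $k$ is jointly concave in $(E,\nu)$. Indeed, since $\nu\lesssim rv$,
\[-d^2k=\frac{(dE-2\nu r^{-2}d\nu)^2}{4k^3}+\frac{d\nu^2}{r^2k}\gtrsim\frac{dE^2}{v^3}+\frac{d\nu^2}{r^2v}.\]
Integrating over $[R_l/2,R_l]$ and $[2R_j,4R_j]$, we obtain
\begin{equation}\label{concave}
-d^2\Phi\gtrsim D_0^{-2}dE^2+\rho_j^{-1}d\nu^2,\qquad D_0:=v_l^2\rho_l^{-1/2}=v_lt_l^{-1/2}.
\end{equation}
Put $D=\min\{D_0,\lambda^2\}$, and rescale by $E=D\xi$, $\nu=\rho_j^{1/2}\eta$. All $(\xi,\eta)$-derivatives of $a$ are bounded. Since $|\partial_E^i\partial_\nu^mk|\lesssim v^{1-2i}\rho^{-m}$ and $v\gtrsim v_l$, we have for $i+m\ge2$
\[|\partial_\xi^i\partial_\eta^m\Phi|\lesssim\int_{r'}^r\Big(\frac\rho{\rho_l}\Big)^{i/2}\Big(\frac{\rho_j}\rho\Big)^{m/2}\rho^{1-(i+m)/2}\frac{dr}r\lesssim1.\]
Let $\Psi=\Phi-tE+\omega\nu$ with any $\omega\in\R$, and let $\nabla=\nabla_{\xi,\eta}$. By the last bound, each integration by parts with $\jb{\nabla\Psi}^{-2}(1-i\nabla\Psi\cdot\nabla)$ gains a factor $\jb{\nabla\Psi}^{-1}$. The same holds in the variable $\xi$ alone. On the rectangle,
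\begin{equation}\label{integrable}
\iint\jb{\nabla\Psi}^{-3}d\xi d\eta\lesssim1,\qquad\sup_\eta\int\jb{\partial_\xi\Psi}^{-3}d\xi\lesssim1.
\end{equation}
To see this when $D=D_0$, use the gradient as a new variable, which \eqref{concave} permits. When $D=\lambda^2$, the range of $\xi$ is bounded, and it suffices to do this in $\eta$. Finally, for $|t|\ge Ct_l$ we have $|\partial_\xi\Psi|\gtrsim D|t|$. Two extra integrations by parts therefore gain the factor
\[N(t)=\one_{|t|\le Ct_l}+\jb{Dt}^{-2}.\]

\emph{Step 3: summation in $\nu$.} We claim that
\begin{equation}\label{Sigma}
|\Sigma|\lesssim\rho_j^{(n-1)/2}DN(t).
\end{equation}
Insert $1=\beta(\eta)+(1-\beta(\eta))$. In the first part, each $E$-integral is $O(DN(t))$ by Step 2. The sum of $|Z_\nu|$ over $\nu\le2\rho_j^{1/2}$ is $O(\rho_j^{(n-1)/2})$, so this part satisfies \eqref{Sigma}.

By \eqref{zonal} and Poisson summation, the second part is bounded by
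\[D\rho_j^{1/2}\sum_\pm\sum_{m\in\Z}\Big|\iint_{\eta>0}e^{i\Psi}a\,(1-\beta(\eta))\,b_\pm\,d\xi d\eta\Big|,\qquad\omega=2\pi m\pm\theta.\]
We have $\sin\theta=|\sin(\partial_\nu\Psi-\partial_\nu\Phi)|\ge|\sin\partial_\nu\Phi|-|\partial_\nu\Psi|$. Together with \eqref{first}, this gives $\eta\lesssim\rho_j^{1/2}\sin\theta+|\partial_\eta\Psi|$, and hence
\[\eta^2\lesssim\nu\sin\theta+|\partial_\eta\Psi|^2.\]
Thus, for $\eta\ge1$, the function $b_\pm$ and its $\eta$-derivatives are $O(\rho_j^{(n-2)/2}\jb{\nabla\Psi}^{n-2})$. Also $|\partial_\eta\Psi|\ge|m|$ by \eqref{first}. After $n+5$ integrations by parts, \eqref{integrable} bounds each integral by $C\rho_j^{(n-2)/2}\jb m^{-2}N(t)$. This proves \eqref{Sigma}.

Since $D_0t_l=\rho_l^{1/2}\ge1$, we have $\norm{DN}_{L^b}\lesssim D_0t_l^{1/b}$ for $b=1,\infty$, and hence for all $b$. The lemma now follows from
\[(R_jR_l)^{-(n-1)/2}(v_jv_l)^{-1/2}\rho_j^{(n-1)/2}D_0=t_l^{-n/2}(v_j/v_l)^{(n-2)/2}.\qedhere\]
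\end{proof}

\begin{proof}[Proof of Proposition \ref{orth}]
By Lemma \ref{local} and \eqref{Sj}, the maps $T_j:L^2\to L^p_tL^q_x$ are uniformly bounded. Let $l\ge j+j_0$ and $\vartheta=1-2/q$. Define $b$ by $1/p=1/q+\vartheta/(2b)$. Since $2\le p\le q$, we have $1\le b\le\infty$.

By \eqref{Sj}, the norm of $T_lT_j^*$ on $L^2_tL^2_x$ is $O((t_jt_l)^{1/2})$. By Young's inequality, Lemma \ref{kernel} bounds its norm from $L^{(2b)'}_tL^1_x$ to $L^{2b}_tL^\infty_x$. Interpolation and the relation $2/p=n\vartheta/2$ give
\[\norm{T_lT_j^*}_{L^{p'}_tL^{q'}_x\to L^p_tL^q_x}\lesssim\Big(\frac{t_j}{t_l}\Big)^{1/q}\Big(\frac{v_j}{v_l}\Big)^{(n-2)\vartheta/2}\lesssim\Big(\frac{\rho_j}{\rho_l}\Big)^{1/q}.\]
In the last step we used $v_j\gtrsim v_l$, $t_jv_j^2=\rho_j$ and $(n-2)\vartheta/2=2/p-1+2/q\le2/q$. By \eqref{growth}, this bound decays exponentially in $l-j$. Schur's test gives $\norm{\sum T_j^*F_j}^2\lesssim\sum\norm{F_j}^2_{L^{p'}_tL^{q'}_x}$, which is the dual of the claim.
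\end{proof}

\subsection{Homogeneous estimates}
\begin{proof}[Proof of \eqref{hom} under {\rm(A)}]
By interpolation with conservation of mass, we may assume $2\le p\le q<\infty$. Put $u_\lambda=e^{-itH}\one_{[\lambda^2,2\lambda^2)}(H)u_0$ for $\lambda^2\in2^\Z$. These are the dyadic pieces of $e^{-itH}Pu_0$ in the time frequency. The Littlewood--Paley inequality for $L^q$-valued functions of $t$ \cite{Bou}, together with $p,q\ge2$, gives
\[\Big\|\sum u_\lambda\Big\|_{L^p_tL^q_x}^2\lesssim\sum\norm{u_\lambda}_{L^p_tL^q_x}^2.\]
So we may assume that $u=e^{-itH}u_0=u_\lambda$ and $\norm{u_0}=1$.

By Proposition \ref{lap} and Kato's theorem \cite{Kat2}, $\norm{\jb x^{-s}u}\lesssim\jb\lambda^{-1/2}$. Write $u=\int e^{-itE}\hat u(E)dE$. For almost every $E$, we have $\hat u(E)\in L^2_{-s}$ and $(H-E)\hat u(E)=0$. Let $c_{\pm,Y}(E)$ be its amplitudes. By \eqref{Msum},
\begin{equation}\label{Mint}
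\int\sum_YM_Y(E)^2dE\lesssim1.
\end{equation}

\emph{Step 1: $c_\pm=\sum_Yc_{\pm,Y}Y$ satisfies $\norm{c_\pm}\lesssim1$.} Let $a(r)=a_0(r/R)$, where $a_0$ is smooth and nondecreasing, vanishes on $[0,1]$, and equals $1$ on $[2,\infty)$. Put $w=r^{(n-1)/2}u$ and $U=(\Lambda^2-1/4)/r^2+V_0$. With inner products in $L^2(S^{n-1})$,
\begin{multline*}
\frac d{dt}\Im\int a\jb{w',w}dr\\
=\int\Big(2a'\norm{w'}^2-\frac{a'''}2\norm w^2-a\jb{U'w,w}+\Re\jb{Ww,2aw'+a'w}\Big)dr.
\end{multline*}
Here $-U'\ge-Cr^{-2s}$. Moreover, $r^{-s}w$ and, by \eqref{cacc}, $r^{-s}w'$ are square integrable on $\R\times\{r>2R_0\}$. As $R\to\infty$, the time integrals of the last three terms are therefore bounded below by $o(1)$. Also, uniformly in $t$,
\[\norm{a\nabla u(t)}^2=\Re\jb{a^2Hu,u}+\int\big(\tfrac12\Delta(a^2)-a^2V\big)|u|^2dx\le2\lambda^2+o(1).\]
Hence $\limsup_{R\to\infty}\iint a'\norm{w'}^2drdt\lesssim\lambda$. On the other hand, \eqref{ode1} shows for each $E$ and $Y$ that
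\[\int a'|w_Y'|^2dr\to\sqrt E\,(|c_{+,Y}|^2+|c_{-,Y}|^2),\]
because the oscillating cross term is $O(1/R)$. The claim follows from Plancherel's theorem and Fatou's lemma.

\emph{Step 2: the region $|x|\ge R_2$.} Put $z_j=u-S_j^+c_+-S_j^-c_-$ on $\R\times\Omega_j^*$. After multiplication by $r^{(n-1)/2}$, its coefficient at $(E,Y)$ is
\[\beta_j(\nu)\Big(w_Y-\sum_\pm c_{\pm,Y}e_\pm\Big)+(1-\beta_j(\nu))w_Y.\]
The second term vanishes unless $\ep_0\rho_j<\nu$, and this implies $R_j\lesssim r_\nu$. Since $t_j^{-1}\sim v/r$ on $\Omega_j^*$, Lemma \ref{ode}, \eqref{Mint} and Step 1 give
\[\sum_jt_j^{-1}\norm{z_j}_{(j)}^2\lesssim\int\sum_Y\Big(\sum_jR_j^{-2\kappa}M_Y^2+\int_{R_0}^{Cr_\nu}v|w_Y|^2\frac{dr}r\Big)dE\lesssim1.\]
Since $(i\partial_t-H_0)u=Wu$ and $t_j\lesssim R_j^{2s}$, \eqref{Sj} also gives
\[\sum_jt_j\norm{(i\partial_t-H_0)z_j}_{(j)}^2\lesssim\norm{\jb x^{-s}u}^2+\sum_j\rho_j^{-2}\lesssim1.\]
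By Lemma \ref{local}, Proposition \ref{orth} and $p,q\ge2$,
\[\norm{\one_{|x|\ge R_2}u}^2_{L^p_tL^q_x}\le\sum_j\norm u^2_{L^p(\R;L^q(\Omega_j))}\lesssim1.\]

\emph{Step 3: the region $|x|<R_2$.} Let $\chi\in C_0^\infty(\{|x|<R_3\})$ equal $1$ on this region. Then $\chi u$ solves the equation with potential $V\one_{|x|<R_3}\in L^d$ and source $[\Delta,\chi]u$. Since $d>n/2$, this equation satisfies all Strichartz estimates on unit time intervals, by the free estimates and Duhamel iteration. We argue as in Lemma \ref{local}, with intervals of length $\jb\lambda^{-1}$. Using \eqref{cacc}, we get
\[\norm{\chi u}_{L^p_tL^q_x}\lesssim\jb\lambda^{1/2}\norm{\chi u}+\jb\lambda^{-1/2}\norm{[\Delta,\chi]u}\lesssim1.\qedhere\]
\end{proof}

\section{The repulsive case}
Assume (R). Cut off $V_0$ inside a large ball, and add a large multiple of a suitable radially decreasing function in $C_0^\infty$. We may then assume that
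\begin{equation}\label{repulsive}
V_0\sim\jb x^{-\mu},\qquad-x\cdot\nabla V_0\gtrsim|x|^2\jb x^{-2-\mu}\qquad\text{on }\R^n.
\end{equation}
Put $B=(\nabla,V_0^{1/2})$, so that $H_0=B^*B$. We use the following results.
\begin{itemize}
\item $H_0$ satisfies \eqref{hom} and \eqref{inh} for all admissible pairs \cite[Theorem 1.1]{Miz}.
\item $\sup_{z\notin\R}\norm{\jb x^{-m}G_0(z)\jb x^{-m}}<\infty$ for $m>1/2+\mu/4$ \cite[Theorem 1.8]{Nak}.
\item For $\varphi\in C_0^\infty((0,\infty))$ and $1<r<\infty$, $\varphi(H_0/\lambda^2)$ is bounded on $L^r$ uniformly in $\lambda$ \cite[Section 2.3]{Miz}.
\item $BH_0^{-1/2}$ is bounded on $L^r$ for $1<r\le2$ \cite{AB}.
\end{itemize}

\subsection{A mixed endpoint estimate}
Since $\jb x^{-s}\notin L^n$, the next bound does not follow from H\"older's inequality. We derive it from the Morawetz identity, which was used for repulsive potentials in \cite{BRV}.

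\begin{lemma}\label{mixed}
If $n\ge3$, then $\norm{\jb x^{-s}\Gamma_0F}\lesssim\norm F_{L^2_tL^{2_*}_x}$.
\end{lemma}

\begin{proof}
Let $F\in C_0^\infty$ have norm one, and let $\sum_\lambda\varphi(\cdot/\lambda^2)=1$ be a dyadic partition of unity on $(0,\infty)$. Put $F_\lambda=\varphi(H_0/\lambda^2)F$ and $u=\Gamma_0F_\lambda$. The results above give
\[\norm u_{L^\infty_tL^2_x}+\norm u_{L^2_tL^{2^*}_x}\lesssim1,\qquad\norm{Bu}_{L^\infty_tL^2_x}+\norm{BF_\lambda}_{L^2_tL^{2_*}_x}\lesssim\lambda.\]
For $R\ge1$ let $a=(R^2+|x|^2)^{1/2}$ and $M=2\nabla a\cdot\nabla+\Delta a$. Then $|Mf|\lesssim|Bf|$ pointwise. Differentiating $\jb{Mu,u}$ in time, we find
\begin{multline*}
\iint\Big(4\nabla^2a(\nabla u,\nabla\bar u)-(\Delta^2a)|u|^2-2(\nabla a\cdot\nabla V_0)|u|^2\Big)dxdt\\
\lesssim\sup_t|\jb{Mu,u}|+\int|\jb{MF_\lambda,u}|dt\lesssim\lambda.
\end{multline*}
All three terms are nonnegative, since $n\ge3$. We have $\nabla^2a\gtrsim1/R$ on $|x|\le R$, and $-\nabla a\cdot\nabla V_0\gtrsim V_0/R$ on $1\le|x|\le R$. For $R=1$ we also have $-\Delta^2a\gtrsim1$ on $|x|\le1$. Thus $\norm{\one_{|x|\le R}Bu}^2\lesssim\lambda R$ for all $R\ge1$. Consequently,
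\begin{equation}\label{mor}
\norm{\jb{x/R}^{-1}Bu}^2\lesssim\lambda R,\qquad\norm{\one_{|x|\le R}u}^2\lesssim\lambda R^{1+\mu}.
\end{equation}

Now suppose that $\lambda R\ge1$. Write $u=\lambda^{-2}Q^*Bu$ with $Q=B\varphi_1(H_0/\lambda^2)$, where $\varphi_1\in C_0^\infty((0,\infty))$ and $\varphi_1(E)=1/E$ on $\supp\varphi$. Clearly $\norm Q\lesssim\lambda$. We claim that $\norm{[x,Q]}\lesssim1$. With $X=(1+H_0/\lambda^2)^{-1}$, we have $Q=BX\varphi_2(X)$ for some $\varphi_2\in C_0^\infty$, and $[x,X]=-2\lambda^{-2}X\nabla X$. So $\norm{[x,X]}\lesssim\lambda^{-1}$ and $\norm{B[x,X]}\lesssim1$. Fourier inversion gives $\norm{[x,\varphi_2(X)]}\lesssim\lambda^{-1}$, and the claim follows.

Therefore $\norm{\jb{x/R}Q\jb{x/R}^{-1}}\lesssim\lambda$, and \eqref{mor} yields $\norm{\one_{|x|\le R}u}^2\lesssim R/\lambda$. We use this for $\lambda\ge R^{-\mu/2}$, and the second bound in \eqref{mor} otherwise. Summation over $\lambda$ gives $\norm{\one_{|x|\le R}\Gamma_0F}\lesssim R^{1/2+\mu/4}$. Summation over dyadic $R$ completes the proof.
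\end{proof}

\subsection{The threshold}
\begin{lemma}\label{super}
The projection $\Pi=1-P$ has finite rank, and its range lies in $H^1\cap L^2_m$ for every $m$. The operators $AG_0(z)A$ and $AG(z)PA$ are uniformly bounded for $0<|\Im z|\le1$.
\end{lemma}

\begin{proof}
The bound for $AG_0(z)A$ follows from Nakamura's estimate, \eqref{iterate} and the proof of Lemma \ref{positive}.

Let $\E_m$ be the space with norm $\norm{\jb x^mB\psi}$. For $e^\phi=(L+|x|^2)^{m/2}$ with $L$ large, we have $|\nabla\phi|^2\le V_0/2$, because $\mu<2$. Hence $\Re\jb{H_0e^{-\phi}f,e^\phi f}\ge\norm{Bf}^2/2$. By the Lax--Milgram lemma, $H_0:\E_m\to(\E_{-m})^*$ is an isomorphism for every $m$.

Since $s>\mu/2$, the map $A:\E_0\to L^2$ is compact. On the range of $\Pi$ we have $\norm{B\psi}\lesssim\norm{A\psi}$, so $\Pi$ has finite rank. Moreover, $H_0^{-1}W$ maps $\E_m$ into $\E_{m+2s-\mu}$. By iteration,
\begin{equation}\label{boot}
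\psi\in\E_0,\ \ H\psi\in\textstyle\bigcap_mL^2_m\quad\Longrightarrow\quad\psi\in\bigcap_m\E_m.
\end{equation}
This gives the decay of zero modes. Eigenfunctions with negative eigenvalues decay exponentially.

Next we show that $AG_0(z)A\to AH_0^{-1}A$ in norm as $z\to0$. For $A_L=A\one_{|x|<L}$,
\[AG_0(z)A_L-AH_0^{-1}A_L=zAG_0(z)H_0^{-1}A_L=O_L(|z|),\]
since $H_0^{-1}A_L$ maps $L^2$ into $L^2_s$. The contribution of $A-A_L$ tends to zero as $L\to\infty$, uniformly for $|z|\le1$, by Nakamura's estimate with some $m<s$.

We now move a possible zero eigenvalue. The operator $H'=H-\Pi$ is injective, and $H'=H_0+AK'A$ with the bounded operator $K'=K-A^{-1}\Pi A^{-1}$. Suppose that $(1+AH_0^{-1}AK')f=0$. Then $\psi=-H_0^{-1}AK'f\in\E_0$ satisfies $A\psi=f$ and $H\psi=\Pi\psi$. By \eqref{boot}, $\psi\in H^1$, so $\psi\in\ker H'=\{0\}$. By the Fredholm alternative,
\[A(H'-z)^{-1}A=(1+AG_0(z)AK')^{-1}AG_0(z)A\]
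is bounded near $z=0$. Since $G(z)P=(H'-z)^{-1}-(H-1-z)^{-1}\Pi$, so is $AG(z)PA$. For the other $z$, use Lemma \ref{positive} and the spectral theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} under {\rm(R)}]
We follow the perturbation scheme of Rodnianski--Schlag \cite{RS}. By Lemma \ref{super} and \cite{Kat2}, $Ae^{-itH_0}$ and $Ae^{-itH}P$ map $L^2$ to $L^2_tL^2_x$, and $A\Gamma PA$ is bounded on $L^2_tL^2_x$. Furthermore,
\begin{equation}\label{GA}
\Gamma_0A:L^2_tL^2_x\to L^p_tL^q_x
\end{equation}
is bounded for every admissible pair. For $p>2$ this follows from the Christ--Kiselev lemma. For $p=2$ it follows from $A_1\in L^n$, the double endpoint estimate for $H_0$, and the dual of Lemma \ref{mixed}. Here and below, duality is combined with time reversal.

Duhamel's formula with $W=AKA$ and \eqref{GA} give \eqref{hom}. For the double endpoint we use
\begin{equation}\label{duh}
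\Gamma P=\Gamma_0P-i(\Gamma_0A)K(A\Gamma P).
\end{equation}
Multiply by $A$ on the right, and note that $PA=A(1-A^{-1}\Pi A)$ with $A^{-1}\Pi A$ bounded. We see that $\Gamma PA$ maps $L^2_tL^2_x$ to $L^2_tL^{2^*}_x$. By duality, $A\Gamma P$ maps $L^2_tL^{2_*}_x$ to $L^2_tL^2_x$. Since $P$ is bounded on $L^{2_*}$ by Lemma \ref{super}, a second use of \eqref{duh} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{counter}}
The notation of Sections 2--4 is no longer in force. We fix an admissible pair with $p<\infty$. The potentials constructed below do not depend on it.

\subsection{Limit equations along trajectories}
The following lemma is a form of the usual coherent state approximation. Let $V$ be bounded, and let $V_*$ satisfy the bounds (V1) on $|x|\ge1$. Assume that $V-V_*=O(|x|^{-b})$ at infinity, where $\mu<b\le1+\mu/2$. Let $J$ be a compact interval, let $R_m\to\infty$, and put $T_m=R_m^b$. Suppose that $\gamma_m$ solves $\gamma_m''=-2\nabla V_*(\gamma_m)$ on $T_mJ$, with
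\[|\gamma_m|\sim R_m,\qquad R_m^{-\mu}/\log R_m\lesssim E_m:=|\gamma_m'|^2/4+V_*(\gamma_m)\lesssim R_m^{-\mu}.\]
With $\gamma_m$ evaluated at $T_mt$, define
\[Q_m(t,y)=T_m\big(V(\gamma_m+T_m^{1/2}y)-V_*(\gamma_m)-T_m^{1/2}y\cdot\nabla V_*(\gamma_m)\big).\]

\begin{lemma}\label{blowup}
Suppose that $Q_m\to Q$ pointwise and that \eqref{hom} holds with constant $C_0$. Then every solution $\psi\in C^1(J;\mathcal S(\R^n))$ of $i\partial_t\psi=(-\Delta+Q)\psi$ satisfies $\norm\psi_{L^p(J;L^q)}\le C_0\norm{\psi(t_0)}$, $t_0\in J$.
\end{lemma}

\begin{proof}
If $T_m^{1/2}|y|\le|\gamma_m|/2$, Taylor's formula gives $|Q_m|\lesssim\jb y^2$. Otherwise $|y|\gtrsim R_m^{1-b/2}$. In both cases $|Q_m|\lesssim\jb y^N$ for a fixed $N$. Let $S_m'=|\gamma_m'|^2/4-V_*(\gamma_m)$ and
\[u_m(t,x)=T_m^{-n/4}e^{i\gamma_m'(t)\cdot(x-\gamma_m(t))/2+iS_m(t)}\,\psi\Big(\frac t{T_m},\frac{x-\gamma_m(t)}{T_m^{1/2}}\Big).\]
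This transformation preserves all admissible norms. Direct computation and dominated convergence give
\begin{gather*}
\norm{(i\partial_t-H)u_m}_{L^1(T_mJ;L^2)}=\norm{(Q-Q_m)\psi}_{L^1(J;L^2)}\to0,\\
\norm{(H-E_m)u_m(T_mt_0)}\lesssim R_m^{-b}+R_m^{-(b+\mu)/2}+R_m^{b/2-1-\mu}=o(E_m).
\end{gather*}
Since $E_m>0$, the second line implies $(1-P)u_m(T_mt_0)\to0$. Thus the inverse transforms of $e^{-i(t-T_mt_0)H}Pu_m(T_mt_0)$ converge to $\psi$ in $C(J;L^2)$. Fatou's lemma gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter} (2)]
As in \cite{GVV}, we confine the wave in the directions transversal to a ray. We may assume $b>\mu$. Write $x=(x_1,x')$. Choose a real $Q\in C_0^\infty(\R^{n-1})$ such that $-\Delta_{x'}+Q$ has an eigenfunction $\phi$ with eigenvalue $e<0$. Let $\zeta\in C_0^\infty((1/2,2))$ be real with $\zeta(1)=1$, and put $R_m=4^m$ and
\[W(x)=\sum_{m\ge1}T_m^{-1}\zeta(x_1/R_m)Q(x'/T_m^{1/2})=O(\jb x^{-b}).\]
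Take $V_*=V_0$. Let $\gamma_m$ start at $(R_m,0)$ and move along the $x_1$-axis with energy $CR_m^{-\mu}$, where $C$ is large. In time $O(T_m)$ it moves by $o(R_m)$, and $T_m^2R_m^{-2-\mu}\to0$. Hence $Q_m\to Q(y')$ for every $J$.

If \eqref{hom} held, Lemma \ref{blowup} would put $e^{-ite}\phi(y')e^{it\partial_1^2}e^{-y_1^2}$ in $L^p_tL^q_x$. But the $p$-th power of its $L^q$ norm is comparable to $\jb t^{-2/n}$, which is not integrable.
\end{proof}

\subsection{A refocusing spiral}
We construct an orbit along which all Jacobi fields starting from zero vanish again simultaneously. The difficult direction is the longitudinal one. It is handled by letting faster particles take longer paths, as in the isochronous beam lines of accelerator optics.

\begin{lemma}\label{hill}
There is a smooth $4\pi$-periodic function $h$ such that every solution of $w''+hw=0$ satisfies $w(4\pi)=w(0)/2$. Moreover, for each $\eta>0$ there are a smooth $f>0$ with $f(\phi+4\pi)=2f(\phi)$ and a solution of $Z''+hZ=f$ such that
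\[Z=Z'=0\ \text{ at }0\text{ and }4\pi,\qquad\int_0^{4\pi}fZ\ge\frac12,\qquad\int_0^{4\pi}f^{2/3}\le\eta.\]
\end{lemma}

\begin{proof}
Let $g>0$ be smooth and locally constant outside $[1,2]+4\pi\Z$, with $g(\phi+4\pi)=2g(\phi)$. Put $w_1=g\sin\phi$ and $h=-w_1''/w_1$. Then $h$ is smooth and periodic, and $h=1$ on $[2,4\pi]$. Since $w_1(0)=w_1(4\pi)=0$ and $w_1'(4\pi)=2w_1'(0)$, the first claim follows from the constancy of the Wronskian.

The integral $\int\chi e^{i\phi}d\phi$ takes every complex value as $\chi$ ranges over the nonnegative functions in $C_0^\infty((2,4\pi))$. So we can choose $f_0=2^{\phi/4\pi}+\chi$ orthogonal on $[0,4\pi]$ to all homogeneous solutions. The solution of $Z_0''+hZ_0=f_0$ with zero Cauchy data at $0$ then has zero Cauchy data at $4\pi$.

Let $Z_1$ equal $\sin(\phi-\pi)$ on $[\pi,7\pi/4]$, equal $\sin(5\pi/2-\phi)$ on $[7\pi/4,5\pi/2]$, and vanish elsewhere. Then
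\[f_1:=Z_1''+hZ_1=\delta_\pi+\sqrt2\,\delta_{7\pi/4}+\delta_{5\pi/2},\qquad\int Z_1f_1=1.\]
Let $\chi_\ep$ be a standard nonnegative mollifier. On $[0,4\pi]$ set $f=f_1*\chi_\ep+\ep f_0$ and $Z=Z_1*\chi_\ep+\ep Z_0$, and extend $f$ by the doubling rule. As $\ep\to0$, we have $\int fZ\to1$ and $\int f^{2/3}=O(\ep^{1/3})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter} (1)]
\emph{Step 1: a change of time.} Let $a=2/(2+\mu)$ and $c=1-2a/3$, and define $L>1$ by $L^{3/2-a}=2$. With $h,f,Z$ from Lemma \ref{hill}, put
\[t(\phi)=\Big(c\int_{-\infty}^\phi f^{2/3}\Big)^{1/c},\qquad\varrho=\Big(\frac{dt}{d\phi}\Big)^{1/2},\qquad K=\frac h{\varrho^4}-\frac{\partial_t^2\varrho}\varrho,\qquad t_0=t(0).\]
Then $\varrho^3=t^af$. The shift $\phi\mapsto\phi+4\pi$ multiplies $t$, $\varrho$ and $K$ by $L$, $L^{1/2}$ and $L^{-2}$, respectively. For $y=\varrho w$,
\begin{equation}\label{liouville}
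\partial_t^2y+Ky=\varrho^{-3}(\partial_\phi^2w+hw).
\end{equation}
Define $\beta>0$ by
\begin{equation}\label{pitch}
4\beta^2\int_0^{4\pi}fZ\,d\phi=\int_{t_0}^{Lt_0}t^{2-2a}dt.
\end{equation}
Since $3-2a=3c$, the right side is a fixed multiple of $(\int_0^{4\pi}f^{2/3})^3$. Thus $\beta^2\lesssim\eta^3$, and $\beta$ is as small as we please.

\emph{Step 2: the potential.} Write $\R^n=\C\times\R^{n-2}$ and $z=a+i\beta$. Let $O_t$ be the rotation of the factor $\C$ by the angle $\beta\log t$, and put $g_t=t^aO_t$. Consider the spiral $\gamma(t)=g_te_1=(t^z,0)$. Its speed is $v=|z|t^{a-1}$, and its tangent turns at the rate $\omega=\beta/t$. Define $U_0$ on $\R^n\setminus\{0\}$ by
\[U_0(g_t\theta)=-t^{2a-2}\big(|z|^2/2+\beta(2a-1)\theta_2\big),\qquad t>0,\ \theta\in S^{n-1}.\]
Then $v^2/2+U_0(\gamma)=0$. We also have $\gamma''=-\nabla U_0(\gamma)$. By invariance, it suffices to check this at $t=1$. The component along $\gamma'$ follows by differentiating the energy relation. The component along $e_2$ follows from $\Im z(z-1)=\beta(2a-1)$. The components in $\R^{n-2}$ vanish by symmetry. For $|\alpha|\le1$,
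\[|\partial^\alpha(U_0+\tfrac12a^2|x|^{-\mu})|\lesssim\beta|x|^{-\mu-|\alpha|}.\]

For small $\ep_1$, the points $\gamma(t)+y$ with $y\perp\gamma'(t)$ and $|y|<\ep_1t^a$ form a tubular neighbourhood of the spiral. Set $U=U_0$ outside it, and inside put
\[U=U_0+\tfrac12\zeta\big(|y|/(\ep_1t^a)\big)\,y\cdot B(t)y.\]
Here $\zeta\in C_0^\infty((-1,1))$ equals $1$ near $0$, and $B(t)$ is a symmetric form on the normal space. Let $N=i\gamma'/v$ be the planar normal. We choose $B$ so that, along $\gamma$,
\[\nabla^2U(N,N)=K-3\omega^2,\qquad\nabla^2U|_{\R^{n-2}}=K\,\mathrm{Id},\]
with no mixed terms between $\C$ and $\R^{n-2}$. Then $U(g_Lx)=L^{2a-2}U(x)$, so $U$ satisfies the bounds (V1) on $|x|\ge1$. The curve $\gamma$ is still a zero energy orbit. Also $|\partial^\alpha(U-U_0)|\le C_\eta\ep_1|x|^{-\mu-|\alpha|}$ for $|\alpha|\le1$.

Define $\sigma>0$ by $\sigma^{2+\mu}a^2=4$. Let $\chi$ be smooth, vanish for $|x|\le1$, and equal $1$ for $|x|\ge2$. Put
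\[V_*(x)=\tfrac12\sigma^2U(x/\sigma),\qquad V=-\jb x^{-\mu}+\chi\,(V_*+|x|^{-\mu}).\]
Choosing first $\eta$ and then $\ep_1$ small, we obtain a potential in the required class. Note that $V-V_*=O(|x|^{-\mu-2})$.

\emph{Step 3: Jacobi fields.} Let $X''=-\nabla^2U(\gamma)X$, and write $X=\tau\gamma'+yN+X_\perp$ with $X_\perp\in\R^{n-2}$. The quantity $e=\gamma'\cdot X'-\gamma''\cdot X$ is constant. Using $(\gamma'/v)'=\omega N$ and $N'=-\omega\gamma'/v$, we find $e=v^2\tau'-2\omega vy$. The $N$-component of the equation reads
\[y''+(\nabla^2U(N,N)-\omega^2)y+2v\omega\tau'=0.\]
Hence
\[y''+Ky=-2e\frac\omega v,\qquad\tau'=\frac e{v^2}+2\frac\omega vy,\qquad X_\perp''+KX_\perp=0.\]
Put $y=\varrho w$ and $b_0=2\beta/|z|$. By \eqref{liouville}, $\partial_\phi^2w+hw=-eb_0f$. So $w=w_0-eb_0Z$ with a homogeneous solution $w_0$. By Lemma \ref{hill}, $w(4\pi)=w(0)/2$, and therefore $y(Lt_0)=L^{a-1}y(t_0)$. The same relation holds for $X_\perp$. The boundary conditions on $Z$ give $\int_0^{4\pi}fw_0=0$. Thus, by \eqref{pitch},
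\[\tau(Lt_0)-\tau(t_0)=\frac e{|z|^2}\int_{t_0}^{Lt_0}t^{2-2a}dt-eb_0^2\int_0^{4\pi}fZ\,d\phi=0.\]
Since $\gamma'(Lt)=L^{a-1}O_L\gamma'(t)$, we conclude that $X(Lt_0)=L^{a-1}O_LX(t_0)$. The Jacobi equation is invariant under $X\mapsto O_L^{-1}X(L\,\cdot)$. So every Jacobi field satisfies
\begin{equation}\label{refocus}
X(t_k)=\ell_kO_L^kX(t_0),\qquad t_k=L^kt_0,\quad\ell_k=L^{(a-1)k},\quad k\ge1.
\end{equation}

\emph{Step 4: Gaussian solutions.} Suppose that \eqref{hom} holds with constant $C_0$. Fix an integer $M$, and let $J=[t_0,t_{M+1}]$. Choose $T_m=L^{k_m}$ with $k_m\ge m$ and $O_L^{k_m}\to\mathrm{Id}$, and put $R_m=T_m^a$. Let $\tilde\gamma_m$ be orbits of $V_*$ with energy $1/m$ which converge to $\sigma\gamma$ on $J$. The orbits $\gamma_m(t)=g_{T_m}\tilde\gamma_m(t/T_m)$ have energy $R_m^{-\mu}/m$. Hence Lemma \ref{blowup} applies with $b=1+\mu/2$ and
\[Q(t,y)=\tfrac14\,y\cdot\nabla^2U(\gamma(t))y.\]

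Let $X_1,X_2$ be the matrix Jacobi fields with Cauchy data $(\mathrm{Id},0)$ and $(0,\mathrm{Id})$ at $t_0$. For $\epsilon>0$ put $Y=\epsilon X_1+i\epsilon^{-1}X_2$. The Wronskian identities show that $Y$ is invertible, and that $Y'Y^{-1}$ is symmetric with imaginary part $(YY^*)^{-1}$. Therefore
\[\psi=(\det Y)^{-1/2}\exp(iy\cdot Y'Y^{-1}y/4)\]
is a Schwartz solution of the limit equation. Its $L^2$ norm depends only on $n$, and $\norm{\psi(t)}_{L^q}^p=C_{n,q}|\det Y(t)|^{-2/n}$.

By \eqref{refocus}, $X_1(t_k)=\ell_kO_L^k$ and $X_2(t_k)=0$. The Wronskian identity then gives $X_2'(t_k)=\ell_k^{-1}O_L^k$. As $\epsilon\to0$, uniformly in $|\xi|\le1$,
\[Y(t_k+\epsilon^2\ell_k^2\xi)=\epsilon\ell_kO_L^k\,(1+i\xi+o(1)).\]
So each of the $M$ disjoint intervals $|t-t_k|\le\epsilon^2\ell_k^2$, $1\le k\le M$, contributes $C_{n,q}\pi/2+o(1)$ to $\norm\psi_{L^p(J;L^q)}^p$. Thus $C_0^p\gtrsim M$ for every $M$, which is impossible.
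\end{proof}

\end{document}
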